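\documentclass{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\RG}{R\Gamma}

\begin{document}
\begin{frontmatter}
\title{Recognizing Zoll Spheres From Their Prime Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A Zoll metric is one whose geodesics are all closed, with a common least period. We prove that a real-analytic metric on the $3$-sphere is Zoll as soon as its prime closed geodesics have bounded length. On spheres of every dimension $n\ge3$, the same holds for smooth metrics whose energy functional is Morse--Bott.
\end{abstract}
\end{frontmatter}

\section{Introduction}

A closed geodesic is \emph{prime} if it is not an iterate of a shorter one, and its length is then a \emph{prime length}. A metric is \emph{Besse} if all geodesics are closed, and \emph{Zoll} if in addition there is only one prime length. Do the prime lengths alone reveal that no geodesic fails to close?

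On surfaces they do. Cristofaro-Gardiner and Mazzucchelli showed that a Reeb flow on a closed connected $3$-manifold is periodic if its closed orbits have a common period, or even periods in an infinite cyclic group, and they asked what happens in higher dimensions \cite{CGM}; see also \cite{MS1}. For geodesic flows of higher-dimensional spheres, even the case of a single prime length has been open. There is a positive answer for quarter-pinched metrics \cite{BTZ}, and there are criteria in terms of min-max values \cite{MS2,GGM}. We answer the one-length and common-period questions for analytic $3$-spheres.

\begin{thm}\label{one}
A real-analytic Riemannian metric on $S^3$ is Zoll if and only if its prime lengths are bounded.
\end{thm}

A Besse manifold has bounded prime lengths \cite{Wad}, and a closed $3$-manifold with finite fundamental group is covered by $S^3$ \cite{MT}. Theorem \ref{one} therefore has the following consequence.

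\begin{cor}\label{c1}
For a closed real-analytic Riemannian $3$-manifold with finite fundamental group, the following are equivalent: all geodesics are closed; the closed geodesics have a common period; the prime lengths are bounded.
\end{cor}

In any dimension, analyticity can be traded for information on the \emph{multipliers} of the closed geodesics, that is, the eigenvalues of their linearized Poincar\'e maps.

\begin{thm}\label{two}
A smooth Riemannian metric on $S^n$, $n\ge3$, is Zoll if
\begin{enumerate}
\item it has finitely many prime lengths, and
\item only finitely many points of the unit circle are multipliers of prime closed geodesics.
\end{enumerate}
\end{thm}

\begin{thm}\label{three}
A smooth Riemannian metric on $S^n$, $n\ge3$, is Zoll if its prime lengths are bounded and its energy functional on the free loop space is Morse--Bott.
\end{thm}

The existence of infinitely many closed geodesics on every Riemannian sphere was proved recently in \cite{OAI}, and extended to all simply connected closed manifolds in \cite{Wang,CDZ2}; see also \cite{CDZ}. Those theorems allow all the geodesics they produce to have the same length. Theorem \ref{two} contains the case of $S^n$, $n\ge3$.

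We use the filling theorem of \cite{OAI} and follow its doubling strategy. Lemmas \ref{round}--\ref{bounded} and the inequality $T(2a)\ge T(a)$ below adapt steps of that paper. We prove them here because our critical sets may be infinite. Two ingredients are new. The first is a second quantity that is monotone under doubling, which forces closed geodesics in every direction. The second is a bound on the local cohomology of analytic families along which a multiplier varies.

We do not settle the question for arbitrary smooth metrics or for arbitrary analytic metrics with $n\ge4$. Nor do we treat unbounded prime lengths lying in a cyclic group.

\section{Delimiting Examples}

\begin{ex}\normalfont
The conclusion cannot be improved from Zoll to round. Let $h\neq0$ be an odd polynomial with $h(1)=0$ and $|h|<1$ on $[-1,1]$. Then
$$(1+h(\cos r))^2dr^2+\sin^2r\,g_{S^{n-1}}$$
is a non-round analytic Zoll metric on $S^n$ \cite[Chapter 4]{Besse}.
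\end{ex}

\begin{ex}\normalfont
The proof must use reversal of loops. Katok's non-reversible Finsler spheres have only finitely many prime closed geodesics \cite{Zil}.
\end{ex}

\begin{ex}\normalfont
On a non-round Berger $3$-sphere, the Hopf fibers are closed geodesics of one length through every point, yet the metric is not Besse. So it is not enough to show that closed geodesics of a given length cover the sphere, which is what the inequality $T(2a)\ge T(a)$ detects.
\end{ex}

\begin{ex}\label{model}\normalfont
The function $x|y|^2$ on $\mathbb R\times\mathbb R^2$ is critical exactly along $y=0$, and its index jumps at $x=0$ although no other critical points branch off. When a unit multiplier varies along a family of closed geodesics, the $m$-th iterate of the family has on the order of $m$ such jumps. The Gromoll--Meyer bound on local homology \cite{GM} then does not apply. The proof of Theorem \ref{one} shows that almost all of these jumps contribute nothing.
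\end{ex}

\section{Proofs}

Throughout, $M=S^n$ with $n\ge3$ and $d=n-1$. Coefficients are in $\F=\mathbb Z/2$, and the constants in $O(\cdot)$ depend only on the metric. Let $\Lambda$ be the space of $H^1$ loops $\mathbb R/\mathbb Z\to M$, containing $M$ as the constant loops. Let $f$ be the square root of the energy and put $\Lambda_a=\{f<a\}$. The set $Z_c$ of closed geodesics of length $c>0$ is identified with a compact subset of the unit tangent bundle $SM$.

The \emph{frequency} $\alpha(\gamma)$ of a closed geodesic is its mean index divided by its length. It is unchanged by iteration and continuous on $Z_c$. By Bott's theory \cite{Bott}, the index of $\gamma\in Z_c$ is $c\alpha(\gamma)+O(1)$.

Local computations take place in the usual finite-dimensional manifolds of geodesic polygons. We use the sheaf notation of \cite{KS} and put
$$\cP_c=(\RG_{\{f\ge c\}}\F)|_{Z_c}.$$
The stalk of $\cP_c$ at $\gamma$ is the critical group of $f$ at $\gamma$. Adding vertices to the polygons adds a positive definite quadratic form to $f$, and so does not change $\cP_c$. If $c$ is an isolated critical value, then $\RG(Z_c;\cP_c)$ computes the finite-dimensional group $H^*(\Lambda_{c+\epsilon},\Lambda_{c-\epsilon})$. Define
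$$Z_{c,t}=Z_c\cap\{\alpha=t\}\qquad\text{and}\qquad C_{c,t}=\RG\big(Z_{c,t};\RG_{\{\alpha\le t\}}\cP_c\big).$$

Call the metric \emph{tame} if there is a finite set $\E\subset[0,\infty)$ such that
\begin{enumerate}
\item[(T1)] there are finitely many prime lengths,
\item[(T2)] only finitely many roots of unity are multipliers of prime closed geodesics with frequency in $\E$, and
\item[(T3)] $H^*(C_{c,t})$ is finite-dimensional for all $c$ and $t$, and vanishes for $t\notin\E$.
\end{enumerate}

The three theorems rest on the following result, whose proof closes the section.

\begin{prop}\label{key}
A tame metric on $S^n$, $n\ge3$, is Besse.
\end{prop}

A Besse metric on $S^n$ is Zoll, by \cite{RW} for $n\ge4$ and by \cite{Dit} for $n=3$. It thus suffices to verify tameness.

\begin{proof}[Proof of Theorems \ref{two} and \ref{three} assuming Proposition \ref{key}]
Suppose (T1) holds and only finitely many frequencies occur. Let $\E$ be the set of these frequencies. Then $C_{c,t}$ is a direct summand of $\RG(Z_c;\cP_c)$, so (T3) holds.

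The mean index is the average of Bott's index function on the unit circle. This function is integer-valued, is locally constant away from the multipliers, and is uniformly bounded for geodesics of bounded length. Under the hypotheses of Theorem \ref{two}, there are therefore finitely many frequencies, and the metric is tame.

Under the hypotheses of Theorem \ref{three}, the prime closed geodesics lie in finitely many connected critical manifolds. Along each of them, the index and nullity of every iterate are constant. Hence so are the frequency and the set of orders of the multipliers that are roots of unity. Again the metric is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one} assuming Proposition \ref{key}]
Assume that the prime lengths are bounded. The function $f$ is analytic near its positive critical points in each polygon manifold, so its critical values are discrete. This gives (T1). For a critical value $c$, let $L$ be the least common multiple of those prime lengths of which $c$ is an integer multiple. Then $c=mL$, and $Z_c$ consists of the $m$-th iterates of $Z_L$. Only finitely many numbers $L$ arise, and every prime length is one of them.

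Fix a polygon manifold for each such $L$, and write $f_0$ for $f$ on it. The compact analytic set $Z_L$ contains finitely many isolated orbits. At any other point, the linearized Poincar\'e map over time $L$ lies in $Sp(4,\mathbb R)$ and has the eigenvalue $1$. Its eigenvalues are therefore $1,1,\lambda,\lambda^{-1}$. By Bott's formula, either $\lambda$ is real and $L\alpha\in\mathbb Z$, or
\begin{equation}\label{angle}
\lambda^{\pm1}=e^{\pm i\theta},\qquad 0<\theta<\pi,\qquad L\alpha\in\mathbb Z\pm\theta/\pi.
\end{equation}
The function $h=\lambda+\lambda^{-1}$ is a trace minus $2$, so it is locally the restriction of an analytic function. It follows that the sets $\{\alpha\le t\}$ are subanalytic. As $\cP_c$ is constructible, each $H^*(C_{c,t})$ is finite-dimensional.

Choose a finite subanalytic stratification of $Z_L$ that satisfies Thom's condition for $f_0$ \cite{Loi}. This means that if $x_i$ converges to a point $\gamma$ of a stratum $S$, then every limit of multiples of $df_0(x_i)$ annihilates $T_\gamma S$. Let $\E$ consist of the frequencies, for all $L$, of
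\begin{itemize}
\item the isolated orbits,
\item the points where $\lambda$ is real or $\theta=2\pi/3$, and
\item the critical points of the restrictions of $h$ to the strata.
\end{itemize}
The function $h$ has finitely many critical values on each stratum, and $\alpha$ is bounded. So $\E$ is finite, and (T2) follows from \eqref{angle}.

It remains to fix $\gamma\in Z_L$ with $t=\alpha(\gamma)\notin\E$, and to prove that $\RG_{\{\alpha\le t\}}\cP_c$ has zero stalk at $\gamma^m$. Let $S$ be the stratum through $\gamma$. Then $\alpha|_S$ is a submersion at $\gamma$.

Use polygons with $m$ times as many vertices. The fixed manifold of the cyclic group $\mathbb Z/m$ is the polygon manifold chosen for $L$, and $f=mf_0$ on it. Put $\omega=e^{i\theta(\gamma)}$. Normal to the fixed manifold, the Hessian at $\gamma^m$ is nondegenerate unless $\omega^m=1$. In that case its kernel is a plane, on which a generator of $\mathbb Z/m$ acts by the rotation $\omega$, of order at least $4$. The equivariant Morse lemma with parameters gives coordinates in which
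\begin{equation}\label{normal}
f(x,y,z)=mf_0(x)+g(x)|y|^2+O(|y|^4)+Q(z).
\end{equation}
Here $x$ ranges over the fixed manifold, $y\in\mathbb R^2$, and $Q$ is a nondegenerate quadratic form. The remainder depends only on $(x,y)$, and its $x$-derivatives are also $O(|y|^4)$. If $\omega^m\ne1$, omit $y$ and let $g$ be any smooth local extension of $t-\alpha$.

In both cases, on $Z_L$ near $\gamma$, the function $g$ equals $t-\alpha$ times a factor bounded between positive constants. To see this when $\omega^m=1$, consider the index form along $x\in Z_L$ on fields that are multiplied by $e^{i\phi}$ after one period. Let $\nu(x,\phi)$ be its eigenvalue nearest zero. The multiplier $\omega$ is simple, so
$$\nu(x,\phi)=\kappa(x,\phi)\,(\phi-\theta(x))\quad\text{with }\kappa\neq0$$
near $(\gamma,\theta(\gamma))$ \cite{Bott}. Averaging the number of negative eigenvalues over $\phi$ gives $\pi L(\alpha(x)-t)=\operatorname{sgn}(\kappa)(\theta(x)-\theta(\gamma))$. Up to a positive factor as above, $g(x)$ is
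$$\nu(x,\theta(\gamma))=\pi L|\kappa|\,(t-\alpha(x)).$$
Consequently $\{\alpha\le t\}=\{g\ge0\}$ in $Z_L$ near $\gamma$, and $dg(\gamma)$ does not annihilate $T_\gamma S$.

Extend $\cP_c$ by zero. It is then the cone of $\F_{\{f>c\}}\to\RG_{\{f\ge c\}}\F$. Up to a shift, these two sheaves are $f^{-1}\F_{(c,\infty)}$ and $f^!\F_{(c,\infty)}$. By \cite[Corollary 6.4.4]{KS}, every covector over $\gamma^m$ in the microsupport of $\cP_c$ is a limit of covectors $-s_i\,df(p_i)$ with $s_i\ge0$ and $p_i\to\gamma^m$.

Suppose $dg(\gamma)$ were such a limit, with $p_i=(x_i,y_i,z_i)$. The $x$-components in \eqref{normal} give
$$-s_im\,df_0(x_i)=(1+s_i|y_i|^2)\big(dg(\gamma)+o(1)\big).$$
Then $dg(\gamma)$ is a limit of multiples of $df_0(x_i)$, contrary to Thom's condition. So $dg(\gamma)$ is not in the microsupport, and $\RG_{\{g\ge0\}}\cP_c$ has zero stalk at $\gamma^m$. This proves (T3).
\end{proof}

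From now on the metric is tame. By (T1), each interval of length one contains $O(1)$ critical values. The proof of Proposition \ref{key} requires four lemmas.

\begin{lemma}\label{local}
The complex $\RG(Z_c;\cP_c)$ has a finite filtration with quotients $C_{c,t}$, $t\in\E$. Each $H^*(C_{c,t})$ has dimension $O(1)$ and is concentrated in degrees $tc+O(1)$.
\end{lemma}

\begin{proof}
By proper base change, $C_{c,t}$ is the stalk at $t$ of $\RG_{(-\infty,t]}R\alpha_*\cP_c$. By (T3) and \cite[Proposition 2.7.2]{KS}, the complex $\RG(\{\alpha>t\};\cP_c)$ changes only when $t$ reaches a point of $\E$, and then changes by $C_{c,t}$. This gives the filtration.

The stalk of $\cP_c$ at $\gamma$ lies in degrees between the index and the index plus the nullity, hence in degrees $c\alpha(\gamma)+O(1)$. Locally closed subsets of $SM$ have cohomological dimension at most $2n-1$. This gives the range of degrees.

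Consider the numbers $j\ell$, where $\ell$ is a prime length and $j$ is either $1$ or the order of one of the roots of unity in (T2). Let $c_0$ be the least common multiple of those that divide $c$, and write $c=mc_0$. There are finitely many possibilities for $c_0$. The set $Z_c$ consists of the $m$-th iterates of $Z_{c_0}$, and for $t\in\E$ this iteration preserves nullities along $Z_{c_0,t}$.

Near $Z_{c,t}$, the Hessian of $f$ is therefore nondegenerate normal to the fixed manifold of $\mathbb Z/m$. The fiberwise Morse lemma and the Thom isomorphism identify $\cP_c$ with $\cP_{c_0}$ on a neighborhood of $Z_{c,t}$, up to a locally constant shift of degree. Thus $\dim H^*(C_{c,t})=\dim H^*(C_{c_0,t})=O(1)$.
\end{proof}

Let $r$ and $\tau$ act on $\Lambda$ by $(r\gamma)(s)=\gamma(-s)$ and $(\tau\gamma)(s)=\gamma(s+\frac12)$. Put $R=\langle r\rangle$ and $K=\langle r,\tau\rangle$. Then $H^*(BK)=\F[w,v]$, where $w$ and $v$ are the nontrivial characters with kernels $\langle\tau\rangle$ and $R$, respectively. For regular $a>0$, define
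$$B=H_R^*(\Lambda,M),\qquad B_a=H_R^*(\Lambda_a,M),\qquad N_a=H_K^*(\Lambda_a,M).$$
Each $B_a$ is finite-dimensional, since $R$ acts freely near every $Z_c$. The Gysin sequence for $R\subset K$ gives an exact sequence
\begin{equation}\label{gysin}
0\to N_a/vN_a\to B_a\to\ker(v\colon N_a\to N_a)\to0.
\end{equation}
The analogous sequence for $1\subset R$ involves $w$, $B_a$ and $H^*(\Lambda_a,M)$.

Evaluation at $0$ is $R$-invariant. Let $e\in H_R^n(\Lambda)$ be the pullback of the generator of $H^n(M)$, so that $e^2=0$.

\begin{lemma}\label{round}
The $\F[w]$-module $B$ is free over $\F[w]/(w^n)$, with a basis $x_k,\ ex_k$ $(k\ge1)$, where $\deg x_k=(2k-1)d$. Each $x_k$ lifts to $H_K^*(\Lambda,M)$, and for odd $k$ there is a lift killed by $v^{n+1}$. For even $k$, the class $ex_k$ also lifts.
\end{lemma}

\begin{proof}
Filter $\Lambda$ by sublevels $M=X_0\subset X_1\subset\cdots$ of the round energy. The pair $(X_k,X_{k-1})$ contains the $k$-fold great circles, a Morse--Bott manifold $SM$ of index $(2k-1)d$. For both $R$ and $K$, the equivariant cohomology of $(\Lambda,X_k)$ therefore vanishes below degree $(2k+1)d$, and is one-dimensional in that degree. Hence the Thom class of $(X_k,X_{k-1})$ extends uniquely to $x_k\in H_K^*(\Lambda,X_{k-1})$.

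We have $H_R^*(SM)=H^*(\mathbb PTM)=\F[w,e]/(w^n,e^2)$. Thus every class in $H_R^*(X_k,X_{k-1})$ extends to $(\Lambda,X_{k-1})$, and the filtration is perfect for $R$. The class $w^nx_k$ comes from $H_R^{2kd+1}(\Lambda,X_k)=0$. This proves the first assertion.

Since $d\ge2$, the map $H_K^{2kd+2}(\Lambda,X_k)\to H_R^{2kd+2}(\Lambda,X_k)$ is injective. Suppose $k$ is odd. Then $\tau$ acts on $SM$ by the antipodal map, so there $v$ is pulled back from $\mathbb RP^n$. Hence $v^{n+1}x_k$ comes from $H_K^{2kd+2}(\Lambda,X_k)$. It vanishes because its restriction to $R$ does.

Suppose $k$ is even. Then $\tau$ acts trivially on $SM$, so $ex_k$ lifts to $H_K^*(X_k,X_{k-1})$. The obstruction to extending this lift lies in $H_K^{2kd+2}(\Lambda,X_k)$, and again vanishes because its restriction to $R$ does. The extension restricts to $ex_k$, since $H_R^{2kd+1}(\Lambda,X_k)=0$.
\end{proof}

The fixed set of $\tau$ in $\Lambda_{2a}$ consists of the doubles of the loops in $\Lambda_a$. In particular, $a$ is regular if $2a$ is, and restriction to the fixed set is an $\F[w,v]$-linear map
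$$\rho\colon N_{2a}\to B_a[v].$$

\begin{lemma}\label{nil}
The kernel and cokernel of $\rho$ are $v$-torsion. Moreover, $B_a$ is killed by $w^\ell$ for some $\ell=O(1+\sqrt a)$.
\end{lemma}

\begin{proof}
We may assume that $2a$ is regular. The filtrations in Lemma \ref{local} are $K$-equivariant and commute with restriction to the fixed set. So, on cochains, restriction is a filtered map of $K$-complexes with $O(a)$ graded pieces
$$C_{c,t}\to C_{c/2,t},\qquad c<2a,\quad t\in\E.$$
The target is zero if $c/2$ is regular.

Near $Z_c$, the group $R$ acts freely, and $K$ acts freely off the fixed set of $\tau$. Hence $w$ is nilpotent on the $R$-cohomology of each of these complexes, and $v$ is nilpotent on the $K$-cohomology of the cone of each piece. The first assertion follows. Put $u=tc/2$. Lemma \ref{local} and the two Gysin sequences now give the following.
\begin{itemize}
\item $H_R^*(C_{c/2,t})$ has dimension $O(1)$ and lies in degrees $u+O(1)$.
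\item $H_K^q(C_{c,t})$ has dimension $O(1)$, and vanishes for $q<2u-O(1)$.
\item $H_K^*(C_{c,t})\to H_R^*(C_{c/2,t})[v]$ is bijective in degrees $q>2u+O(1)$.
\end{itemize}

For an integer $s\ge0$, follow restriction by the projection onto the terms divisible by $v^s$. This composite is induced by a filtered chain map. On the piece $(c,t)$, it is an isomorphism in degrees $2s-1$, $2s$ and $2s+1$ unless $s=u+O(1)$. Indeed, for larger $s$ the projection discards nothing, and for smaller $s$ both sides vanish.

In degree $2s$, the composite for $(\Lambda_{2a},M)$ is a map
$$\psi_s\colon N_{2a}^{2s}\to\bigoplus_{j\le s}B_a^j.$$
The dimension of the cohomology of a mapping cone is subadditive over a filtration, in each degree. Each piece contributes $O(1)$ for $O(1)$ values of $s$, and so
\begin{equation}\label{budget}
\sum_s(\dim\ker\psi_s+\dim\operatorname{coker}\psi_s)=O(a).
\end{equation}

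Suppose $y\in B_a^j$ and $w^{3p}y\ne0$. Let $0\le\sigma<p$ and $s=j+\sigma$, and let $V$ be the span of $y,wy,\dots,w^\sigma y$. Take $z$ with $\psi_s(z)\in V\setminus\{0\}$. The coefficient of $\rho(z)$ of lowest degree in $B_a$ is $w^iy$ for some $i\le\sigma$. That of $\rho(w^{2p}z)$ is then $w^{i+2p}y\ne0$, whose degree exceeds $s+p$. So $w^{2p}z$ is a nonzero element of $\ker\psi_{s+p}$. Therefore
$$\dim\ker\psi_{s+p}\ge\dim(V\cap\operatorname{im}\psi_s)\ge\sigma+1-\dim\operatorname{coker}\psi_s.$$
Summing over $\sigma$ and using \eqref{budget} gives $p^2=O(a)$.
\end{proof}

We need two published results, valid for every smooth metric on $S^n$ with $n\ge3$.
\begin{itemize}
\item \emph{Resonance} \cite[Theorem 1.1]{HR}. There is $\vartheta>0$ such that, for each nonzero $z\in H_j(\Lambda)$, the infimum of those $a$ for which $z$ comes from $\Lambda_a$ is $\vartheta j+O(1)$.
\item \emph{Filling} \cite[Theorem 6.1]{OAI}. There is $D$ such that, for every $a$ and in every degree, a mod $2$ cycle in $\Lambda_a$ that bounds in $\Lambda$ bounds in $\Lambda_{a+D}$.
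\end{itemize}
Both hold relative to $M$, because evaluation retracts each $\Lambda_a$ onto $M$.

Let $A_k\subset B$ be the summand generated by $x_i$ and $ex_i$ for $i\le k$. Its top degree is $(2k+1)d+1$. By resonance, we can choose $k(a)=a/(2d\vartheta)+O(1)$ so that $H^*(\Lambda,M)\to H^*(\Lambda_a,M)$ is injective in every degree where $A_{k(a)}$ is nonzero. For small $a$, take $k(a)=0$ and $A_0=0$.

\begin{lemma}\label{bounded}
The kernel and cokernel of $A_{k(a)}\to B_a$ have dimension $O(1)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the differential graded $\F[w]$-module of $R$-equivariant cochains of $(\Lambda,M)$, and $\Phi_a$ that of $(\Lambda_a,M)$. The cone of $w$ on either one computes ordinary cohomology. Since $\F[w]$ is a principal ideal domain, $\Phi$ is quasi-isomorphic to its cohomology $B$. So $A_{k(a)}\to B_a$ is induced by a morphism $A_{k(a)}\to\Phi\to\Phi_a$ in the derived category. Let $Y$ be the cone of this morphism. We must bound $\dim H^*(Y)$.

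The cone of $w$ on $A_{k(a)}$ gives a subspace of $H^*(\Lambda,M)$. This subspace contains all classes of degree less than $(2k(a)+1)d$, and it injects into $H^*(\Lambda_a,M)$. The quotient $W$ of $H^*(\Lambda_a,M)$ by its image is the cohomology of the cone of $w$ on $Y$.

Two kinds of classes contribute to $W$. First, there are restrictions of the remaining global classes. By resonance these have degree $a/\vartheta+O(1)$, so they span a space of dimension $O(1)$. Second, there is the cokernel of $H^*(\Lambda,M)\to H^*(\Lambda_a,M)$. By filling, its dual lies in the image of the boundary map from $H_*(\Lambda_{a+D},\Lambda_a)$. Lemma \ref{local} now shows that $\dim W=O(1)$, and that $W$ lies in degrees $ta+O(1)$ with $t\in\E\cup\{1/\vartheta\}$.

Decompose $H^*(Y)$ into cyclic graded $\F[w]$-modules. Each summand contributes to $W$ at its lowest and at its highest degree, so there are $O(1)$ summands. By Lemma \ref{nil} and the relation $w^nB=0$, each has length $O(1+\sqrt a)$. For large $a$, its two ends must therefore correspond to the same value of $t$, and its length is $O(1)$. For bounded $a$, only finitely many maps $A_{k(a)}\to B_a$ occur, up to isomorphism.
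\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For a finite module $V$ over $\F[w]/(w^n)$, put
$$\delta(V)=n\dim(V/wV)-\dim V.$$
This integer is nonnegative, and it vanishes exactly when $V$ is free. Let $J_a$ be the image of $B$ in $B_a$. Let $P_a\subset J_a$ be the $\F[w]$-submodule generated by the $x_k$ with $k$ odd. Define
$$T(a)=\dim B_a-\dim J_a\qquad\text{and}\qquad\Delta(a)=\delta(J_a).$$
Since $A_{k(a)}$ is free, Lemma \ref{bounded} shows that $T$ and $\Delta$ are bounded. Both are locally constant on the set of regular values.\vskip5pt

\noindent\textbf{Claim.} If $2a$ is regular, then $T(2a)\ge T(a)$. If equality holds, then multiplication by $e$ is injective on $P_{2a}$, and
$$\Delta(2a)\ge\Delta(a)+2\delta(P_{2a}).$$

\begin{proof}[Proof of Claim]
Write $N=N_{2a}$ and $P=P_{2a}$. By \eqref{gysin}, $N$ is a finitely generated graded $\F[v]$-module. By Lemma \ref{nil}, its rank is $\dim B_a$. Let $q$ be the number of its cyclic torsion summands. Then \eqref{gysin} gives
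\begin{equation}\label{total}
\dim B_{2a}=\dim B_a+2q.
\end{equation}

Let $I\subset N$ be the $\F[w,v]$-submodule generated by the restrictions of the lifts in Lemma \ref{round}. Let $I_0$ be its $v$-torsion submodule and $J'$ its image in $B_{2a}$. Then $J_{2a}=J'+eP$.

The lifts are defined on all of $\Lambda$, so $\rho$ embeds $I/I_0$ in $J_a[v]$. Also $\dim I_0/vI_0=\dim\ker(v|_{I_0})\le q$. The lifts of the odd $x_k$ are torsion, so $P$ lies in the image of $I_0/vI_0$. Hence
\begin{align*}
\dim J'&\le\dim I/vI=\operatorname{rank}I+\dim I_0/vI_0\le\dim J_a+q,\\
\dim eP&\le\dim P\le\dim I_0/vI_0\le q.
\end{align*}
Adding these and using \eqref{total} gives $T(2a)\ge T(a)$.

Assume equality. Then all the displayed inequalities are equalities, and $J_{2a}=J'\oplus eP$. In particular, $e$ is injective on $P$, and
\begin{equation}\label{equal}
J'/P\cong I/(I_0+vI),\qquad (I/I_0)[v^{-1}]\cong J_a[v,v^{-1}].
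\end{equation}
By the second isomorphism, $I/I_0$ needs at least $\dim J_a/wJ_a$ generators over $\F[w,v]$. By the first, $J'/P$ then needs at least that many over $\F[w]$.

Next we show that $P/wP\to J'/wJ'$ is injective. Suppose $p\in P$ and $p=wz$ with $z\in J'$. Write $z=p'+z_0+ez_1$, where $p'\in P$ and $z_0,z_1$ lie in the $\F[w]$-span of the even $x_k$. Since $e^2=0$,
$$e(p-wp')=wez_0\in eP\cap J'=0.$$
As $e$ is injective on $P$, we get $p=wp'$, as required.

Counting generators of $J'$ and of $eP\cong P$ now gives
$$\dim J_{2a}/wJ_{2a}\ge\dim J_a/wJ_a+2\dim P/wP.$$
Since $\dim J_{2a}=\dim J_a+2\dim P$, the Claim follows.
\end{proof}

Choose an open interval $U$ of regular values on which the pair $(T,\Delta)$ attains its lexicographic maximum. Let $b\in2^jU$ be regular, with $j\ge1$. Apply the Claim successively to $b/2^j,\dots,b/2$. At each step $(T,\Delta)$ stays maximal. Hence $P_b$ is free, and $e$ is injective on it. The submodules generated by distinct odd $x_k$ occupy disjoint degrees, so each is zero or free. Therefore
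\begin{equation}\label{jump}
k\text{ odd and }x_k\ne0\text{ in }B_b\quad\Longrightarrow\quad ew^{n-1}x_k\neq0\text{ in }B_b.
\end{equation}

Taking $j$ large, choose regular values $b_1<b_2$ in $2^jU$ with $b_2-b_1$ arbitrarily large. Consider the odd $k$ with $k(b_1)+2\le k\le k(b_2)$. Their classes $x_k$ have distinct degrees, all above those of $A_{k(b_1)}$. By Lemma \ref{bounded}, only $O(1)$ of them are nonzero in $B_{b_1}$, and only $O(1)$ of them vanish in $B_{b_2}$.

So there are an odd $k$ and a critical value $c\in(b_1,b_2)$ such that $x_k$ vanishes in $B_{c-\epsilon}$ but not in $B_{c+\epsilon}$, for small $\epsilon>0$. Lift $x_k$ to $H_R^*(\Lambda_{c+\epsilon},\Lambda_{c-\epsilon})$. By \eqref{jump}, the product of this lift with $ew^{n-1}$ is nonzero. This relative group can be computed in any invariant neighborhood of $Z_c$. Thus the class $ew^{n-1}$, of degree $2n-1$, is nonzero on every such neighborhood.

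By continuity of \v Cech cohomology, $\check H^{2n-1}(Z_c/R)\neq0$. But $Z_c/R$ is a closed subset of the connected closed $(2n-1)$-manifold $\mathbb PTM$, and a proper closed subset has no \v Cech cohomology in that degree. Therefore $Z_c=SM$, and every geodesic is closed.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BTZ} W. Ballmann, G. Thorbergsson and W. Ziller, Existence of closed geodesics on positively curved manifolds, J. Differential Geom. 18 (1983).
\bibitem{Besse} A. L. Besse, \emph{Manifolds all of whose Geodesics are Closed}, Springer, 1978.
\bibitem{Bott} R. Bott, On the iteration of closed geodesics and the Sturm intersection theory, Comm. Pure Appl. Math. 9 (1956).
\bibitem{CDZ} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces, arXiv:2610.21054.
\bibitem{CDZ2} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesics on manifolds with finite fundamental group, arXiv:2612.19995.
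\bibitem{CGM} D. Cristofaro-Gardiner and M. Mazzucchelli, The action spectrum characterizes closed contact 3-manifolds all of whose Reeb orbits are closed, arXiv:1901.10617.
\bibitem{Dit} J. Dittmer, The Berger conjecture for three dimensional manifolds, arXiv:2610.41006.
\bibitem{GGM} V. L. Ginzburg, B. Z. G\"urel and M. Mazzucchelli, On the spectral characterization of Besse and Zoll Reeb flows, arXiv:1909.03310.
\bibitem{GM} D. Gromoll and W. Meyer, Periodic geodesics on compact Riemannian manifolds, J. Differential Geom. 3 (1969).
\bibitem{HR} N. Hingston and H.-B. Rademacher, Resonance for loop homology of spheres, J. Differential Geom. 93 (2013).
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.
\bibitem{Loi} T. L. Loi, Verdier and strict Thom stratifications in o-minimal structures, Illinois J. Math. 42 (1998).
\bibitem{MS1} M. Mazzucchelli and S. Suhr, A characterization of Zoll Riemannian metrics on the 2-sphere, arXiv:1711.11285.
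\bibitem{MS2} M. Mazzucchelli and S. Suhr, A min-max characterization of Zoll Riemannian metrics, arXiv:1809.08689.
\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci Flow and the Poincar\'e Conjecture}, Amer. Math. Soc., 2007.
\bibitem{OAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, September 24, 2026, github.com/openai/math.
\bibitem{RW} M. Radeschi and B. Wilking, On the Berger conjecture for manifolds all of whose geodesics are closed, Invent. Math. 210 (2017).
\bibitem{Wad} A. W. Wadsley, Geodesic foliations by circles, J. Differential Geom. 10 (1975).
\bibitem{Wang} Y. Wang, A solution to the closed geodesic problem for simply connected manifolds, arXiv:2612.26942.
\bibitem{Zil} W. Ziller, Geometry of the Katok examples, Ergodic Theory Dynam. Systems 3 (1983).
\end{thebibliography}

\end{document}
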